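\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\inte}{int}
\allowdisplaybreaks

\title{The Alexandrov theorem for arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

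\begin{document}

\begin{abstract}
We show that, for every norm on Euclidean space, the only sets of finite perimeter that are critical for the anisotropic perimeter at fixed volume are finite unions of equal Wulff shapes.
This proves a conjecture of Maggi for all even surface tensions, including the crystalline ones, in every dimension.
No regularity is assumed for the norm or for the set.
The result follows from a Heintze-Karcher inequality, which we obtain from an optimal transportation argument and a one-sided integration by parts.
\end{abstract}

\maketitle

\section{Introduction}

Alexandrov's theorem~\cite{alexandrov} states that a closed, connected, embedded hypersurface of constant mean curvature is a round sphere.
Ros~\cite{ros} and Montiel-Ros~\cite{montiel-ros} derived it from the equality case of the Heintze-Karcher inequality~\cite{heintze-karcher}.
Delgadino and Maggi~\cite{delgadino-maggi} carried this argument over to sets of finite perimeter, where the critical points of the isoperimetric problem are the finite unions of equal balls.

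The corresponding problem for crystals concerns a surface tension that depends on the normal.
Let $F$ be a norm on $\bR^{n+1}$, with dual norm $F^\circ$ and Wulff shape $W := \{F^\circ \leq 1\}$.
For a set $E$ of finite perimeter, with reduced boundary $\partial^* E$ and outer normal $\nu$, we write
\[
P_F(E) := \int_{\partial^* E} F(\nu) \, d\cH^n .
\]
When $W$ is a polytope, $F$ is called crystalline, and $P_F$ has only one-sided derivatives.
Accordingly, $E$ is a \emph{critical point of $P_F$ at fixed volume} if
\[
\frac{d}{dt}\Big|_{t=0^+} P_F(f_t(E)) \geq 0
\]
for every smooth family of diffeomorphisms $f_t$, equal to the identity outside a fixed compact set, with $f_0 = \mathrm{id}$ and $|f_t(E)| = |E|$.
Maggi~\cite{maggi-conjecture} conjectured that Alexandrov's theorem holds for these critical points, for every convex surface tension; see also~\cite{dmmn,dks}.
Our main result confirms this for all norms.

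\begin{thm}\label{thm:main}
Let $n \geq 1$, let $F$ be any norm on $\bR^{n+1}$, and let $E$ be a set of finite perimeter with $0<|E|<\infty$.
Then $E$ is a critical point of $P_F$ at fixed volume if and only if, up to a null set,
\[
E = (c_1 + rW) \cup \dots \cup (c_m + rW)
\]
for some $r>0$ and finitely many translates of $rW$ whose pairwise intersections are $\cH^n$-null.
\end{thm}

\begin{cor}\label{cor:local}
Let $F$ and $E$ be as above.
If $P_F(E) \leq P_F(E')$ whenever $|E'|=|E|$ and $|E \triangle E'|$ is sufficiently small, then $E = c+rW$ up to a null set.
\end{cor}

The Euler-Lagrange equation involves a selection from the subdifferential $\partial F(\nu) = \{ z \in W : z \cdot \nu = F(\nu)\}$, known as a Cahn-Hoffman field.

\begin{definition}\label{def:curvature}
A set $E$ of finite perimeter with $0<|E|<\infty$ has \textbf{bounded $F$-mean curvature} $H$ if $H$ is a bounded Borel function on $\partial^*E$ and there is a Borel map $z$ on $\partial^* E$, with $z \in \partial F(\nu)$, such that
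\begin{equation}\label{eqn:EL}
\int_{\partial^* E} \bigl( F(\nu) \dv X - \nu \cdot DX\, z \bigr) \, d\cH^n = \int_{\partial^* E} H \, X \cdot \nu \, d\cH^n \qquad \text{for all } X \in C^1_c(\bR^{n+1};\bR^{n+1}).
\end{equation}
\end{definition}

If $F$ is not differentiable, the pair $(z,H)$ need not be unique, and our results apply to every choice.
Critical points satisfy~\eqref{eqn:EL} with $H$ constant, and we prove Theorem~\ref{thm:main} by showing that they attain equality in the following Heintze-Karcher inequality.

\begin{thm}\label{thm:HK}
Let $F$ be any norm on $\bR^{n+1}$ and let $E$ have bounded $F$-mean curvature $H>0$. Then
\[
|E| \leq \frac{n}{n+1} \int_{\partial^* E} \frac{F(\nu)}{H} \, d\cH^n .
\]
\end{thm}

For smooth elliptic integrands and smooth domains, these results are due to He-Li-Ma-Ge~\cite{hlmg}.
The closest earlier work is that of De Rosa-Kolasi\'nski-Santilli~\cite{dks}, who treated sets of finite perimeter when $F$ is elliptic of class $C^{2,\alpha}$ and $\cH^n(\overline{\partial^* E} \setminus \partial^* E)=0$.
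The last condition follows from lower density bounds, of the kind supplied by the recent anisotropic Michael-Simon inequalities of De Philippis-Pigati~\cite{dephilippis-pigati} and Firester-Tsiamis~\cite{firester-tsiamis}; see also~\cite{dft,kolasinski-santilli} for the related regularity theory.
For general norms, Morgan~\cite{morgan} classified the equilibrium curves in the plane.
In higher dimensions, Delgadino-Maggi-Mihaila-Neumayer~\cite{dmmn} obtained the conclusion for sets that are limits of smooth almost critical points of smooth approximating energies.
To our knowledge, the conjecture was open for crystalline norms in $\bR^3$, even among Lipschitz domains.
The conjecture also makes sense for convex surface tensions that are not even.
Our proof uses $F(-\nu)=F(\nu)$, and we do not treat that case.

\subsection{Strategy of the proof}
We adapt an idea from Tsiamis's proof of the sharp isoperimetric inequality for varifolds~\cite{tsiamis}, which builds on Brendle-Eichmair~\cite{brendle-eichmair}.
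There, the first variation is tested with a mollified optimal transport potential.
A lower bound that is uniform in the mollification gives the singular part of the limiting Laplacian a sign, and the absolutely continuous part is estimated by a blowup at good points.
The resulting integration by parts inequality needs no information about the singular set.

In Section~\ref{section:density}, we test~\eqref{eqn:EL} with a transport potential whose Hessian has been truncated.
Together with a martingale estimate, this gives a lower density bound for every norm.
In Section~\ref{section:distance}, we prove an integration by parts inequality for a distance function from the boundary.
The second order rectifiability used in~\cite{tsiamis} is of no help here, because crystalline curvature is not a pointwise function of second derivatives.
Instead, we measure distance in an auxiliary polyhedral norm in general position.
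Its balls touch the boundary at vertices, so a first order blowup suffices to recover $H$.
In Section~\ref{section:HK}, we use this inequality to approximate $E$ by sets with a lower mean curvature bound for smooth norms, to which the Montiel-Ros argument applies.
The equality case is analyzed in Section~\ref{section:rigidity}.
We use the basic theory of sets of finite perimeter~\cite{afp,maggi-book} freely.

\section{A density estimate by optimal transportation}\label{section:density}

In Sections~\ref{section:density}--\ref{section:HK}, the set $E$ has bounded $F$-mean curvature, with $|H| \leq \Lambda$. We write
\[
\mu := F(\nu) \, \cH^n \mres \partial^* E, \qquad \Sigma := \spt \mu, \qquad \omega := \nu / F(\nu), \qquad S := I - z \otimes \omega,
\]
so $Sv = v - (\omega \cdot v) z$ and $\tr S = n$.
The pair $(z,\omega)$ lies in the compact set
\[
\cP := \{ (z,\omega) : F^\circ(z) = F(\omega) = z \cdot \omega = 1\},
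\]
and $S$ is unchanged under $(z,\omega) \mapsto (-z,-\omega)$.
Equation~\eqref{eqn:EL} becomes
\begin{equation}\label{eqn:stress}
\int \tr (S \, DX) \, d\mu = \int H \, \omega \cdot X \, d\mu .
\end{equation}
We will often use that $\tr(S\,D(\varphi Y)) = \varphi \tr(S\,DY) + \nabla \varphi \cdot SY$.

\begin{proposition}\label{prop:density}
There is a constant $c>0$, depending only on $F$, such that $\mu(B_r(x)) \geq c r^n$ for all $x \in \Sigma$ and $0<r \leq c/(1+\Lambda)$.
\end{proposition}

We begin with the test function.
Convex functions with similar properties were constructed by De Masi and Gasparetto~\cite{demasi-gasparetto}.
We obtain ours from a Brenier potential, by a regularization in the spirit of Lasry-Lions~\cite{lasry-lions}.

\begin{lemma}\label{lemma:potential}
For every non-empty bounded open set $A \subset \bR^n$, there is a $u \in C^{1,1}(\bR^n)$ with
\[
|\nabla u| \leq (|A|/|B^n|)^{\frac1n}, \qquad 0 \leq D^2 u \leq I, \qquad \Delta u \geq 1 \quad \text{a.e. in } A.
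\]
\end{lemma}
\begin{proof}
Let $\ell := (|A|/|B^n|)^{1/n}$.
By Brenier's theorem~\cite{brenier}, there is a convex function of the form $U(x) = \sup_{|\xi| \leq \ell} (h(\xi) + x \cdot \xi)$ whose gradient transports Lebesgue measure on $A$ to Lebesgue measure on $B_\ell$.
Its Alexandrov Hessian satisfies $\det D^2 U = 1$ a.e.\ in $A$, by~\cite[Theorem 4.4]{mccann}.
Let $\psi := \frac12|x|^2 - U$, with convex envelope $\psi^{**}$, and define $u := \frac12 |x|^2 - \psi^{**} \geq U$.
We compute
\[
\psi^*(p) = \tfrac12 |p|^2 + V(p), \qquad V(p) := \sup_{|\xi| \leq \ell} \bigl( h(\xi) + \tfrac12|\xi|^2 + p \cdot \xi \bigr), \qquad u(x) = \inf_p \bigl( V(p) + \tfrac12 |x-p|^2 \bigr).
\]
Thus $u$ is the Moreau envelope of a convex $\ell$-Lipschitz function, which gives the first two properties.

Let $x \in A$ be a point where $u$ and $U$ are twice differentiable and $\det D^2U=1$.
If $u(x) = U(x)$, then $D^2 u(x) \geq D^2 U(x)$, so $\Delta u(x) \geq n$ by the arithmetic-geometric mean inequality.
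Otherwise, $\psi^{**}(x) < \psi(x)$.
Since $\psi$ is continuous and superlinear, $\psi^{**}$ is then affine on a segment with $x$ in its interior, so $D^2u(x)$ has the eigenvalue $1$.
\end{proof}

For $\tau \in \{0,\frac13\}^{n+1}$ and $m \in \mathbb{Z}$, let $\cD^\tau_m$ consist of the cubes $2^{-m}([0,1)^{n+1} + j + (-1)^m \tau)$ with $j \in \mathbb{Z}^{n+1}$.
For fixed $\tau$, these partitions are nested.
Every ball of radius $2^{-m}$ lies in a cube of $\cD^\tau_{m-3}$ for some $\tau$, because in each coordinate the endpoints of the two grids are at least $\frac83 2^{-m}$ apart.
We write $S_J$ for the $\mu$-average of $S$ over a cube $J$.

The next lemma shows that a small density ratio can only increase at a scale where $S$ oscillates.
Step 3 of its proof is a version of Allard's strong constancy argument~\cite{allard}.

\begin{lemma}\label{lemma:one-step}
There is an integer $K$, depending only on $F$, with $K^{-1} < |B^n| \min_{|\nu|=1} F(\nu)$ and the following property.
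Suppose that the ball $B = B_r(x)$, with $r = 2^{-m}$, satisfies
\[
\Lambda r \leq K^{-1}, \qquad 0 < \mu(B) \leq K^{-1} r^n, \qquad \mu(B_{r/2}(x)) \geq 2^{-n} \mu(B).
\]
Then, for every $\tau$ and every matrix $Q$ with $|Q| \leq \max_{\cP} |S|$, we have
\[
\sum_{J \in \cD^\tau_{m+K}, \ J \subset B} \mu(J) \, |S_J - Q|^2 \geq K^{-1} \mu(B).
\]
\end{lemma}
\begin{proof}
Suppose that the assertion fails for all large $K$, with sets $E_K$ and matrices $Q_K$.
We rescale so that $B = B_1(0)$.
Then $|H_K| \leq K^{-1}$ and $\mu_K(B) \leq K^{-1}$, and we let $\hat\mu_K := (\mu_K \mres B) / \mu_K(B)$.

\smallskip \noindent \textbf{Step 1: The limit.}
Along a subsequence, $Q_K \to Q$ and the measures $(\mathrm{id},z,\omega)_\# \hat\mu_K$ converge weak-$\ast$ to a measure $V$ on $B \times \cP$.
Its first marginal $\hat\mu$ satisfies $\hat\mu(B) \leq 1$ and $\hat\mu(\bar B_{1/2}) \geq 2^{-n}$.
The cubes now have side $2^{-K}$.
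Hence, for $\varphi \in C^1_c(B)$ and large $K$, the Cauchy-Schwarz inequality gives $|\int \varphi (S-Q_K) \, d\hat\mu_K| \leq C_\varphi (2^{-K} + K^{-1/2})$. Therefore,
\begin{equation}\label{eqn:constant-Q}
\int \varphi \, S \, dV = Q \int \varphi \, d\hat\mu .
\end{equation}
Passing to the limit in~\eqref{eqn:stress}, we find $\int \nabla \varphi \cdot Qb \, d\hat\mu = 0$ for all $\varphi \in C_c^\infty(B)$ and $b \in \bR^{n+1}$.
If $Q$ were invertible, $\hat\mu$ would be a multiple of Lebesgue measure, and $\hat\mu(\bar B_{1/2}) \leq 2^{-n-1}$.
Consequently, $Qb=0$ for some $b$ with $F^\circ(b)=1$.

\smallskip \noindent \textbf{Step 2: The projection.}
Fix $0 \leq \varphi \in C^1_c(B)$ with $\int \varphi \, d\hat\mu>0$.
Let $\gamma$ be the second marginal of $\varphi V$, normalized to a probability measure on $\cP$.
By~\eqref{eqn:constant-Q}, we have $b = \int (\omega \cdot b) z \, d\gamma$.
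Since $|\omega \cdot b| \leq 1$ and $F^\circ(z)=1$, this forces $|\omega \cdot b| = 1$ on $\spt \gamma$.
Let $\gamma'$ be the image of $\gamma$ under $(z,\omega) \mapsto (\omega \cdot b)(z,\omega)$, so that $\omega \cdot b=1$ on $\spt \gamma'$ and $b = \int z \, d\gamma'$.

For $(z,\omega) \in \spt \gamma'$, the function $(z',\omega') \mapsto \omega \cdot z'$ is at most $1$ and has $\gamma'$-mean $1$, so it equals $1$ on $\spt \gamma'$.
Thus, every such $\omega$ is orthogonal to the subspace $L$ spanned by the vectors $z'-b$, for $(z',\omega') \in \spt\gamma'$.
Let $p$ be one of these vectors $\omega$, and extend a basis $e_1, \dots, e_l$ of $L$ to a basis $e_1,\dots,e_n$ of $p^\perp$.
For $M \geq 1$, let $\iota : \bR^n \to p^\perp$ be the linear map with columns $Me_1, \dots, Me_l, e_{l+1}, \dots, e_n$.
Define $\Pi : \bR^{n+1} \to \bR^n$ by $\Pi b = 0$ and $\Pi \iota = I$.
On $\spt \gamma'$, we have
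\[
\Pi S \iota = I - \Pi(z-b) \otimes \iota^T \omega, \qquad |\Pi(z-b)| \leq C/M, \qquad |\iota^T \omega| \leq C,
\]
with $C$ independent of $M$.
We fix $M$ so large that the continuous function $f := (\|\Pi S \iota - I\| - \frac12)_+$ on $\cP$, defined with the operator norm, vanishes on $\spt \gamma'$.
It then vanishes on $\spt \gamma$ as well, and hence $\int \varphi f \, d\hat\mu_K \to 0$.

\smallskip \noindent \textbf{Step 3: The test field.}
Because $\cH^n(\partial^* E_K \cap B) \leq C/K$, the set $\Pi(\partial^* E_K \cap B)$ lies in a bounded open set $A$ with $|A| \leq C/K$.
Let $u_\eta$ be a mollification of the function from Lemma~\ref{lemma:potential}.
Since $0 \leq D^2 u_\eta \leq I$, we have $\tr(\Pi S \iota \, D^2 u_\eta) \geq \frac12 \Delta u_\eta - n f$.
Testing~\eqref{eqn:stress} with $X(x) = \varphi(x) \, \iota \nabla u_\eta(\Pi x)$ gives
\[
\frac12 \int \varphi \, \Delta u_\eta(\Pi x) \, d\hat\mu_K \leq n \int \varphi f \, d\hat\mu_K + C K^{-\frac1n}.
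\]
We have $\Delta u_\eta \geq 0$, and $\liminf_{\eta \downarrow 0} \Delta u_\eta \geq 1$ at every point of $A$.
By Fatou's lemma, the left-hand side may be replaced by $\frac12 \int \varphi \, d\hat\mu_K$.
Sending $K \to \infty$, we obtain $\int \varphi \, d\hat\mu = 0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Let $q$ be a large integer depending only on $F$.
Suppose that $x_0 \in \partial^* E$ and $r = 2^{-m_0}$ satisfy $\Lambda r \leq K^{-1}$ and
\begin{equation}\label{eqn:small-ball}
\mu(B_{2r}(x_0)) \leq 2^{-nq} K^{-1} r^n .
\end{equation}
Let $S^\tau_m$ be the conditional expectation of $S$ on $\cD^\tau_m$ with respect to $\mu \mres B_{2r}(x_0)$, and define $D_m := \sum_\tau |S^\tau_{m+K} - S^\tau_{m-3}|^2$.
Martingale differences are orthogonal, so
\begin{equation}\label{eqn:square-function}
\sum_{m \geq m_0} \int_{B_{2r}(x_0)} D_m \, d\mu \leq C (K+3) \, \mu(B_{2r}(x_0)).
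\end{equation}

For $x \in \partial^* E \cap B_r(x_0)$, the ratios $\Theta_m := 2^{mn} \mu(B_{2^{-m}}(x))$ satisfy
\[
\Theta_{m_0} \leq 2^{-nq}K^{-1}, \qquad \Theta_{m+1} \leq 2^n \Theta_m, \qquad \lim_{m \to \infty} \Theta_m = |B^n| F(\nu(x)) > K^{-1}.
\]
Hence, there are at least $q$ indices $m \geq m_0$ with $\Theta_m \leq K^{-1}$ and $\Theta_{m+1} > \Theta_m$.
For each of them, some $S^\tau_{m-3}$ is a constant $Q$ on $B_{2^{-m}}(x)$, and Lemma~\ref{lemma:one-step} applies. This gives
\[
\frac{q}{K} \leq \sum_{m \geq m_0} \frac{1}{\mu(B_{2^{-m}}(x))} \int_{B_{2^{-m}}(x)} D_m \, d\mu .
\]
Covering a ball $B_s(x')$ by boundedly many sets of diameter less than $s$, we see that
\[
\int_{B_s(x')} \frac{d\mu(x)}{\mu(B_s(x))} \leq C(n).
\]
We integrate over $x \in B_r(x_0)$ and use Fubini's theorem and~\eqref{eqn:square-function} to obtain
\[
\mu(B_r(x_0)) \leq C K(K+3) q^{-1} \mu(B_{2r}(x_0)) \leq 2^{-n-1} \mu(B_{2r}(x_0)),
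\]
provided $q$ is large.
In particular,~\eqref{eqn:small-ball} holds with $r/2$ in place of $r$.
By iteration, $\mu$ has $n$-density zero at $x_0$, which is impossible on $\partial^*E$.
Thus,~\eqref{eqn:small-ball} fails for all such $x_0$ and $r$.
The proposition follows because $\partial^* E$ is dense in $\Sigma$.
\end{proof}

Since $\mu$ is finite, Proposition~\ref{prop:density} shows that $\Sigma$ is compact and $\cH^n(\Sigma)<\infty$.
The function $\mathbf{1}_E$ is a.e.\ constant on each component of $\bR^{n+1} \setminus \Sigma$.
Hence, $E$ agrees up to a null set with a bounded open set $\Omega$ that is a union of such components.
For $y \in \Omega$, we write
\[
d(y) := \min_{x \in \Sigma} F^\circ(x-y),
\]
and all level sets of distance functions from $\Sigma$ are taken inside $\Omega$.
The following consequences of a density bound are standard; compare~\cite{cll}.

\begin{lemma}\label{lemma:content}
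For $x \in \partial^* E$, the sets $(\Sigma - x)/s$ converge to $\nu(x)^\perp$ locally in the Hausdorff sense as $s \downarrow 0$.
Moreover, $s^{-1} |\{ d<s\}| \to P_F(E)$.
\end{lemma}
\begin{proof}
By De Giorgi's theorem, the blowups of $\mu$ at $x$ converge to $F(\nu) \cH^n \mres \nu^\perp$, and those of $\Omega$ converge to $\{h : h \cdot \nu<0\}$.
The first assertion therefore follows from Proposition~\ref{prop:density}.

Let $0 \leq \varphi \in C_c(\bR^{n+1})$ be positive on $2W$, and let $m_s(y) := \int \varphi(\frac{x-y}{s}) \, d\mu(x)$.
For small $s$, we have $m_s \geq cs^n$ on $\{d<s\}$. Thus,
\[
\frac{|\{d<s\}|}{s} = \int j_s \, d\mu, \qquad j_s(x) := \frac1s \int_{\{d<s\}} \frac{\varphi(\frac{x-y}{s})}{m_s(y)} \, dy \leq C.
\]
For $x \in \partial^*E$, the sets $(\{d<s\}-x)/s$ converge locally in measure to the slab $\{-F(\nu) < h \cdot \nu < 0\}$, so
\[
j_s(x) \to \int_{\{-F(\nu) < h \cdot \nu < 0\}} \frac{\varphi(-h)}{F(\nu) \int_{\nu^\perp} \varphi(x'-h) \, d\cH^n(x')} \, dh = 1 .
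\]
We conclude by dominated convergence.
\end{proof}

\section{An integration by parts inequality for distance functions}\label{section:distance}

Fix $\ve \in (0,1)$, and let $N_0$ be a norm that is smooth away from the origin and satisfies $(1+\frac{\ve}{4})F^\circ \leq N_0 \leq (1+\frac{\ve}{2}) F^\circ$.
We choose a norm $N$ whose unit ball is a polytope, such that
\begin{equation}\label{eqn:N}
F^\circ \leq N \leq (1+\ve) F^\circ, \qquad F(\xi - \nabla N_0(v)) \leq \tfrac{1}{12} \quad \text{for all } v \neq 0, \ \xi \in \partial N(v).
\end{equation}
Every norm sufficiently close to $N_0$ has these properties, because the subgradients of convex functions converge locally uniformly where the limit is $C^1$.
For a fixed non-zero vector, the rotations that make it perpendicular to some edge of the polytope form a null set.
By Fubini's theorem, after a small rotation we may therefore assume that, for $\mu$-a.e.\ $x$, the function $v \mapsto \nu(x) \cdot v$ has a unique maximum point $a(x)$ on $\{N \leq 1\}$.
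This point is a vertex, and
\begin{equation}\label{eqn:vertex}
F^\circ(a(x)) \leq 1, \qquad a(x) \cdot \nu(x) \geq (1+\ve)^{-1} F(\nu(x)).
\end{equation}
For $y \in \Omega$, we define $\rho(y) := \min_{x \in \Sigma} N(x-y)$.

\begin{definition}
A point $x \in \partial^* E$ is a \textbf{good point} if $a(x)$ is uniquely determined and $x$ is a $\mu$-Lebesgue point of $z$, $\omega$, and $H$.
\end{definition}

\begin{proposition}\label{prop:IBP}
There are Borel maps $Z : \Omega \to W$ and $g : \Omega \to [-\Lambda,\Lambda]$ with the following properties.
\begin{enumerate}[(i)]
\item $-Z \cdot \nabla \rho = F(\nabla \rho)$ a.e.\ in $\Omega$.
\item $\int_\Omega g \varphi \, dy \leq - \int_\Omega Z \cdot \nabla \varphi \, dy$ for every non-negative $\varphi \in \mathrm{Lip}_c(\Omega)$.
\item For every good point $x$ there is an $s_0(x)>0$ such that, for $0<s \leq s_0(x)$, the point $y = x - s a(x)$ lies in $\Omega$, has $x$ as its only $N$-nearest point in $\Sigma$, and satisfies $\rho(y)=s$ and $g(y) = H(x)$.
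\end{enumerate}
\end{proposition}

The inequality $\dv Z \geq -\Lambda$ contained in $(ii)$ replaces the maximum principle of Solomon-White~\cite{solomon-white} for smooth elliptic integrands.
Curvature bounds were expressed in this distributional form by Chambolle-Morini-Ponsiglione~\cite{cmp} in their work on crystalline flows.

\begin{proof}
For $\delta>0$ and $y \in \Omega$, we write $v := x-y$ and $k(v) := e^{-N(v)/\delta}$, and define
\[
w(y) := \int k(v) \, d\mu(x), \qquad \la f \rg := \frac{1}{w(y)} \int f \, k(v) \, d\mu(x), \qquad u_\delta := \delta \log w .
\]
In Steps 1--3, $y$ ranges over a compact subset of $\Omega$ and $\delta$ is small.
The constants $C$ may depend on this compact set, but not on $\delta$.
For every $\eta>0$, Proposition~\ref{prop:density} gives $c(\eta) e^{-(\rho+\eta)/\delta} \leq w \leq C e^{-\rho/\delta}$. Hence,
\begin{equation}\label{eqn:laplace}
u_\delta \to -\rho \qquad \text{and} \qquad \la |N(v) - \rho(y)| \rg \to 0 \qquad \text{uniformly as } \delta \downarrow 0.
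\end{equation}
By Fubini's theorem, for a.e.\ $y$ the quantities
\[
\xi := \nabla N(v), \qquad \alpha := \xi \cdot z(x)
\]
are defined for $\mu$-a.e.\ $x$, and we may differentiate under the integral sign.
In particular, $\nabla u_\delta = \la \xi \rg$.
All identities involving derivatives below hold for a.e.\ $y$.

\smallskip \noindent \textbf{Step 1: The first variation.}
We test~\eqref{eqn:stress} with $X = k(v) b$, for $b$ constant, and with $X = k(v) v$.
These fields are only Lipschitz.
They are admissible for a.e.\ $y$, because their mollifications converge in $W^{1,1}_{\mathrm{loc}}$, and both sides of~\eqref{eqn:stress} are convolutions with compactly supported measures.
Using $\xi \cdot v = N(v)$, we obtain
\begin{equation}\label{eqn:tested}
\nabla u_\delta = \la \alpha \, \omega \rg - \delta \la H \omega \rg, \qquad \la N(v) \rg = \la \alpha \, \omega \cdot v \rg + \delta \bigl( n - \la H \omega \cdot v \rg \bigr).
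\end{equation}
Since $|\omega \cdot v| \leq N(v)$, the second identity and~\eqref{eqn:laplace} show that
\begin{equation}\label{eqn:alpha}
\la |\alpha| \rg \geq \tfrac34 .
\end{equation}

\smallskip \noindent \textbf{Step 2: The averaged field.}
Let $\vartheta : \bR \to [-1,1]$ be smooth and odd, with $\vartheta = 0$ on $[0,\frac1{12}]$, $\vartheta \geq 0$ on $[0,\infty)$, and $\vartheta = 1$ on $[\frac16,\infty)$.
The function $1-|\vartheta|$ is smooth, non-negative and compactly supported, so $(\vartheta')^2 \leq C(1-|\vartheta|)$.
We define
\[
\theta := \vartheta(\nabla N_0(v) \cdot z(x)), \qquad Z_\delta := \la \theta z \rg, \qquad \beta := \la 1-|\theta| \rg, \qquad g_\delta := \la H\omega \rg \cdot Z_\delta .
\]
The factor $\theta$ orients every sheet of $\partial^*E$ away from $y$.
The field $Z_\delta$ is locally Lipschitz, with $F^\circ(Z_\delta) \leq 1-\beta$, and $|g_\delta| \leq \Lambda$.
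Differentiating, we find
\[
\delta \dv Z_\delta = \la \theta \alpha \rg - Z_\delta \cdot \nabla u_\delta - \delta \la z \cdot \nabla_v \theta \rg .
\]
By~\eqref{eqn:N}, we have $\theta \alpha \geq 0$ everywhere, and $|\alpha| \leq \frac14$ wherever $|\theta|<1$.
Thus, $\la \theta \alpha \rg \geq \la |\alpha| \rg - \frac14\beta$.
The last term is at most $C \delta \sqrt{\beta} \leq \frac14 \beta + C\delta^2$ in absolute value. Therefore,
\begin{equation}\label{eqn:base}
\delta \dv Z_\delta \geq \la |\alpha| \rg - \tfrac12 \beta - Z_\delta \cdot \nabla u_\delta - C\delta^2 .
\end{equation}
We insert the first identity of~\eqref{eqn:tested} in two ways.
First, it gives $Z_\delta \cdot \nabla u_\delta \leq (1-\beta) \la |\alpha| \rg - \delta g_\delta$, so~\eqref{eqn:alpha} and~\eqref{eqn:base} imply
\begin{equation}\label{eqn:A}
\delta \dv Z_\delta \geq \tfrac14 \beta + \delta g_\delta - C \delta^2 .
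\end{equation}
Second, it gives $\la |\alpha| \rg \geq F(\nabla u_\delta) - \Lambda \delta$.
Using this in~\eqref{eqn:base} and adding twice~\eqref{eqn:A}, we arrive at
\begin{equation}\label{eqn:B}
3 \delta \dv Z_\delta \geq F(\nabla u_\delta) - Z_\delta \cdot \nabla u_\delta - C\delta .
\end{equation}

\smallskip \noindent \textbf{Step 3: The limit.}
Along a sequence $\delta \downarrow 0$, the fields $Z_\delta$ converge weak-$\ast$ in $L^\infty(\Omega)$ to a field $Z$ with values in $W$.
Let $g := \liminf g_\delta$ along this sequence, which is defined at every point of $\Omega$.
By~\eqref{eqn:A}, we have $\dv Z_\delta \geq g_\delta - C\delta$, and $(ii)$ follows from Fatou's lemma.

Since $Z_\delta$ is bounded and $\dv Z_\delta$ is locally bounded below, $\dv Z_\delta$ is bounded in $L^1_{\mathrm{loc}}(\Omega)$.
For $0 \leq \varphi \in C_c^1(\Omega)$, the uniform convergence~\eqref{eqn:laplace} therefore yields
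\[
\int \varphi \, Z_\delta \cdot \nabla (u_\delta + \rho) = - \int (u_\delta + \rho) \dv (\varphi Z_\delta) \to 0 .
\]
Moreover, $\delta \int \varphi \dv Z_\delta \to 0$.
By lower semicontinuity and~\eqref{eqn:B}, we conclude that
\[
\int \varphi \, F(\nabla \rho) \leq \liminf \int \varphi \, F(\nabla u_\delta) \leq \lim \int \varphi \, Z_\delta \cdot \nabla u_\delta = - \int \varphi \, Z \cdot \nabla \rho .
\]
The reverse inequality holds pointwise because $Z \in W$. This proves $(i)$.

\smallskip \noindent \textbf{Step 4: The blowup.}
Let $x_0$ be a good point, and write $a := a(x_0)$ and $p := \omega(x_0)/(\omega(x_0) \cdot a)$.
Then $p \cdot a = 1$, while $p \cdot a' < 1$ for every other vertex $a'$ of $\{N \leq 1\}$.
The same is true of $p+p'$, for every small $p' \perp a$. Consequently,
\[
N(sa + h) \geq s + p \cdot h + c \, |\pi_{a^\perp} h| \qquad \text{for all } s>0 \text{ and } h \in \bR^{n+1},
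\]
where constants now depend on $x_0$.
For $x_0 + h \in \Sigma$, Lemma~\ref{lemma:content} gives $p \cdot h = o(|h|)$, while $|h| \leq C(|\pi_{a^\perp}h| + |p \cdot h|)$.
Thus, after decreasing $c$,
\begin{equation}\label{eqn:cone}
s + c|h| \leq N(sa+h) \leq s + C|h| \qquad \text{for } x_0+h \in \Sigma,
\end{equation}
provided $|h| \leq r_0$, for some $r_0>0$.
If $s \leq s_0(x_0)$ is small compared to $r_0$, the triangle inequality gives~\eqref{eqn:cone} for $|h| > r_0$ as well.
Hence, $x_0$ is the only $N$-nearest point of $\Sigma$ to $y = x_0 - sa$, at distance $s$.
Since $a \cdot \nu(x_0)>0$ and $\Omega$ blows up to a half-space, we have $y \in \Omega$ for very small $s$.
The segment does not meet $\Sigma$, so the same holds for all $0<s \leq s_0(x_0)$.

For such a point $y$, the bounds~\eqref{eqn:cone} and Proposition~\ref{prop:density} give
\[
\la |f - f(x_0)| \rg \leq C \delta^{-n} \int |f(x) - f(x_0)| \, e^{-c|x-x_0|/\delta} \, d\mu(x)
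\]
for every bounded Borel function $f$.
We have $\mu(B_r(x_0)) \leq Cr^n$ for all $r>0$, because $x_0 \in \partial^*E$.
Hence, the right-hand side tends to zero with $\delta$ whenever $x_0$ is a Lebesgue point of $f$.
This applies to $H \omega$ and to $\theta z$.
Finally, $p \in \partial N(a)$ and $p \cdot z(x_0) = (\omega(x_0) \cdot a)^{-1} \geq 1$, so~\eqref{eqn:N} shows that $\theta = 1$ at $x = x_0$.
We conclude that $Z_\delta(y) \to z(x_0)$ and $g_\delta(y) \to H(x_0)$, which proves $(iii)$.
\end{proof}

We will use Proposition~\ref{prop:IBP} through the following variational property of the sets $\Omega_s := \{\rho>s\}$.

\begin{lemma}\label{lemma:outward}
If $s>0$ and $G$ is a set of finite perimeter with $\Omega_s \subset G \Subset \Omega$, then
\[
P_F(G) \geq P_F(\Omega_s) + \int_{G \setminus \Omega_s} g \, dy .
\]
\end{lemma}
\begin{proof}
For $\eta>0$, let $\psi := \min\{1, (\rho - s - \eta)_+/\eta\}$.
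A sufficiently fine mollification $\varphi$ of $\mathbf{1}_G$ has compact support in $\Omega$ and satisfies $\varphi \geq \psi$.
By Jensen's inequality, Proposition~\ref{prop:IBP} and the coarea formula,
\[
P_F(G) \geq \int F(\nabla \varphi) \geq - \int Z \cdot \nabla \psi - \int Z \cdot \nabla (\varphi - \psi) \geq \frac1\eta \int_{s+\eta}^{s+2\eta} P_F(\Omega_\sigma) \, d\sigma + \int g (\varphi - \psi).
\]
We remove the mollification, send $\eta \downarrow 0$, and use the lower semicontinuity of $P_F$.
\end{proof}

\section{Proof of the Heintze-Karcher inequality}\label{section:HK}

We call a norm $\Phi$ \emph{elliptic} if $\Phi^2$ is smooth with positive definite Hessian away from the origin; the same is then true of $\Phi^\circ$.
Elliptic norms are dense among all norms.
Let $\Phi$ be elliptic, with Wulff shape $W_\Phi$, and let $h$ be a bounded continuous function.
A bounded set $G$ of finite perimeter is \emph{outward minimizing for $(\Phi,h)$} if, for some open set $U \Supset G$,
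\begin{equation}\label{eqn:outward}
P_\Phi(G') \geq P_\Phi(G) + \int_{G' \setminus G} h \, dy \qquad \text{whenever } G \subset G' \subset U .
\end{equation}
Comparison with $G \cup B_r(x)$ and the isoperimetric inequality give the usual estimate
\begin{equation}\label{eqn:complement}
|B_r(x) \setminus G| \geq c r^{n+1} \qquad \text{for small } r,
\end{equation}
at every point $x$ in the support of Lebesgue measure on $\bR^{n+1} \setminus G$.
By the Lebesgue density theorem, $G$ agrees a.e.\ with the complement of this support, and we always use this open representative.
We define
\[
d_G(y) := \min_{x \notin G} \Phi^\circ(x-y), \qquad \Gamma_t(G) := \{ x \in \partial^* G : x - t \nabla \Phi(\nu(x)) + t \inte W_\Phi \subset G \}.
\]
The sets $\Gamma_t(G)$ decrease as $t$ increases.
The next lemma is the Jacobian estimate of Montiel-Ros~\cite{montiel-ros}, in a weak form close to those of~\cite{delgadino-maggi,dks}.
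We include the proof because $h$ may change sign.

\begin{lemma}\label{lemma:jacobian}
If $G$ is outward minimizing for $(\Phi,h)$, then for every $t_0 \geq 0$,
\[
|\{d_G>t_0\}| \leq \int_{t_0}^\infty \int_{\Gamma_t(G)} \Bigl( 1 - \frac{t h}{n} \Bigr)_+^n \, \Phi(\nu) \, d\cH^n \, dt .
\]
\end{lemma}
\begin{proof}
The function $d_G$ is locally semiconcave in $G$.
By Alexandrov's theorem~\cite[Theorem 14.25]{villani}, at a.e.\ $y \in G$ it has a second order expansion, and $\nabla d_G$ is differentiable at $y$ relative to its domain.
At such a point, we write
\[
t := d_G(y), \qquad p := -\nabla d_G(y), \qquad \zeta := \nabla\Phi(p), \qquad x := y + t \zeta .
\]
Then $\Phi(p)=1$, and $x$ is the unique nearest point to $y$ outside $G$.
Differentiating $\Phi(p)=1$ gives $D^2 d_G \, \zeta = 0$.
The matrix $D^2\Phi(p)$ annihilates $p$ and is positive definite on $p^\perp$.
Hence, $D\zeta = -D^2\Phi(p) D^2 d_G$ restricts to an endomorphism $A$ of $p^\perp$ with real eigenvalues $\kappa_1,\dots,\kappa_n$.
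The function $\Phi^\circ(x - \cdot)$ touches $d_G$ from above at $y$, and $D^2\Phi(p) D^2\Phi^\circ(t\zeta) = t^{-1} I$ on $p^\perp$.
It follows that $1+t\kappa_i \geq 0$.

\smallskip \noindent \textbf{Step 1:} We claim that
\begin{equation}\label{eqn:jacobian}
\Bigl(1 - \frac{t h(x)}{n}\Bigr)_+^n \det(I+tA) \geq 1 .
\end{equation}
Fix $\eta>0$ and let $R := (D^2\Phi(p) + p \otimes p)^{-1}$.
Let $\phi(y')$ be the second order Taylor polynomial of $d_G$ at $y$, minus $\frac\eta2 R(y'-y) \cdot (y'-y)$.
Near $y$, the set $M := \{\phi = t\}$ is a smooth hypersurface, on which
\begin{equation}\label{eqn:strict}
d_G(y') \geq t + c|y'-y|^2 .
\end{equation}
The field $\zeta_M := \nabla \Phi(-\nabla \phi)$ has tangential derivative $A + \eta I$ at $y$.
Since $1 + t(\kappa_i+\eta)>0$, the map $(y',\sigma) \mapsto y' + \sigma \zeta_M(y')$ is a diffeomorphism from a neighborhood of $(y,t)$ in $M \times \bR$ onto a small ball $B$ centered at $x$.
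We regard $\sigma$ and $Y := \zeta_M(y')$ as functions on $B$. They satisfy
\[
\Phi^\circ(Y) = \Phi(\nabla \sigma) = Y \cdot \nabla \sigma = 1, \qquad \dv Y(x) = \sum_{i=1}^n \frac{\kappa_i + \eta}{1+t(\kappa_i+\eta)} .
\]
Let $O := B \cap \{\sigma < t + \eta'\}$ for small $\eta'>0$.
A point of $B \setminus G$ has $\sigma \geq d_G(y')$, so~\eqref{eqn:strict} shows that $O \setminus G$ shrinks to $x$ as $\eta' \downarrow 0$.
This set has positive measure by~\eqref{eqn:complement}.
Using~\eqref{eqn:outward}, the submodularity of the perimeter and the divergence theorem, we obtain
\[
\int_{O \setminus G} h \leq P_\Phi(G \cup O) - P_\Phi(G) \leq P_\Phi(O;B) - P_\Phi(O \cap G;B) \leq \int_{O \setminus G} \dv Y .
\]
Therefore, $h(x) \leq \dv Y(x)$, which means that $\sum_i (1+t(\kappa_i+\eta))^{-1} \leq n - th(x)$.
Sending $\eta \downarrow 0$, we see that every $1+t\kappa_i$ is positive, and~\eqref{eqn:jacobian} follows from the arithmetic-geometric mean inequality.

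\smallskip \noindent \textbf{Step 2:}
Consider the map $\Psi(y) := (x,t)$ on the set of points $y$ as above.
It is differentiable relative to this set at each point, so it is Lipschitz on countably many pieces and the area formula applies~\cite[3.1.8, 3.2.3]{federer}.
We have $D\Psi \, \zeta = (0,-1)$ and $D\Psi \, e = (e + tAe,0)$ for $e \in p^\perp$, while $\zeta \cdot p/|p| = \Phi(p/|p|)$.
Thus, the Jacobian is $J\Psi = \det(I+tA)/\Phi(p/|p|)$, and~\eqref{eqn:jacobian} gives
\[
|\{d_G>t_0\}| \leq \int_{\{d_G>t_0\}} \Bigl(1 - \frac{t h(x)}{n}\Bigr)_+^n \, \Phi(p/|p|) \, J\Psi \, dy .
\]
The set $G$ contains $y + t \inte W_\Phi$, which has $x$ on its boundary.
By~\eqref{eqn:complement}, $x$ lies in the essential boundary of $G$, which agrees with $\partial^*G$ up to an $\cH^n$-null set.
The product of this null set with $\bR$ is $\cH^{n+1}$-null and does not contribute to the area formula.
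If $x \in \partial^* G$, then $p/|p| = \nu(x)$.
In that case, $x \in \Gamma_t(G)$ and $y = x - t \nabla\Phi(\nu(x))$ is determined by $(x,t)$.
The lemma follows.
\end{proof}

We now transfer the information of Section~\ref{section:distance} to elliptic norms.

\begin{proposition}\label{prop:approximation}
There are elliptic norms $F_j$, continuous functions $h_j$ with $|h_j| \leq \Lambda+1$, and sets $G_j$ that are outward minimizing for $(F_j,h_j)$, such that
\[
F \leq F_j \leq (1+j^{-1}) F, \qquad \{d>j^{-1}\} \subset G_j \Subset \Omega,
\]
and such that the measures $\mu_j := F_j(\nu) \, \cH^n \mres \partial^* G_j$ satisfy
\begin{equation}\label{eqn:law}
\int \psi(h_j) \, d\mu_j \to \int \psi(H) \, d\mu \qquad \text{for every } \psi \in C(\bR).
\end{equation}
\end{proposition}
\begin{proof}
We fix $\ve \in (0,1)$ and use the notation of Section~\ref{section:distance}.

\smallskip \noindent \textbf{Step 1: The obstacle.}
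By Lusin's theorem, there is a compact set $\cG$ of good points, with $\mu(\Sigma \setminus \cG) \leq \ve$, on which $H$ and $a$ are continuous and $s_0$ is bounded below.
The coarea formula and~\eqref{eqn:N} give
\[
\int_0^s P_F(\Omega_\sigma) \, d\sigma = \int_{\{\rho<s\}} F(\nabla \rho) \leq (1+\ve) |\{d<s\}| .
\]
By Lemma~\ref{lemma:content}, we can therefore fix $s \in (0,\ve)$ with $2s \leq \inf_{\cG} s_0$ and $P_F(\Omega_s) \leq (1+\ve)^2 P_F(E)$.

The segments $\{x - \sigma a(x) : \frac s2 \leq \sigma \leq 2s\}$, for $x \in \cG$, are pairwise disjoint by Proposition~\ref{prop:IBP}$\,(iii)$.
Their union $T$ is thus homeomorphic to the compact set $\cG \times [\frac s2,2s]$, and $g|_T$ is continuous.
Using a continuous extension of $g|_T$ and cutoff functions, we find continuous functions $g_k$ with
\[
|g_k| \leq \Lambda, \qquad g_k = g \ \text{ on } T, \qquad g_k \to g \ \text{ in } L^1(\Omega).
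\]

\smallskip \noindent \textbf{Step 2: The minimizers.}
Let $\Phi_k$ be elliptic norms with $F \leq \Phi_k \leq (1+k^{-1})F$.
By the direct method, there is a set $G^k$ that minimizes
\[
P_{\Phi_k}(G) - \int_G (g_k - \ve) \, dy \qquad \text{among sets with } \Omega_s \subset G \subset \Omega_{s/2} .
\]
Comparing with $\Omega_s$ and applying Lemma~\ref{lemma:outward}, we find
\[
P_{\Phi_k}(G^k) - P_{\Phi_k}(\Omega_s) + \ve |G^k \setminus \Omega_s| \leq \int_{G^k \setminus \Omega_s} g_k \leq P_F(G^k) - P_F(\Omega_s) + \|g_k-g\|_{L^1(\Omega)} .
\]
Since $F \leq \Phi_k$, this implies $|G^k \setminus \Omega_s| \to 0$.
The first inequality then gives
\begin{equation}\label{eqn:upper}
P_{\Phi_k}(G^k) \leq (1+\ve)^3 P_F(E) \qquad \text{for large } k.
\end{equation}

Suppose that $y$ lies in the support of Lebesgue measure on $G^k$, with $\rho(y) \leq \frac34 s$.
For $r \leq r_1$, with $r_1>0$ independent of $k$ and $y$, the ball $B_r(y)$ is disjoint from $\Omega_s$, so $G^k \setminus B_r(y)$ is a competitor.
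Together with the isoperimetric inequality, this shows that $m(r) := |G^k \cap B_r(y)|$ satisfies $m^{n/(n+1)} \leq C(m' + m)$ a.e.
After decreasing $r_1$, we obtain $|G^k \setminus \Omega_s| \geq m(r_1) \geq c r_1^{n+1}$, with $c$ independent of $k$.
This is impossible for large $k$.
Hence, $G^k \subset \Omega_{3s/4}$ up to a null set, and $G^k$ is outward minimizing for $(\Phi_k, g_k - \ve)$, with $U = \Omega_{s/2}$.

\smallskip \noindent \textbf{Step 3: The distribution of the curvature.}
For a vertex $a$, let $\cG_a := \{ x \in \cG : a(x) = a\}$, and let $T_a \subset T$ be the union of the corresponding segments.
Each segment has an initial interval outside $\Omega_{3s/4}$ and a final interval inside $\Omega_s$.
By the slicing theory of $BV$ functions~\cite[Theorem 3.108]{afp}, on almost every line parallel to $a$, each segment of $T_a$ contains a point of $\partial^* G^k$.
Moreover, $g_k = H(x)$ along the segment of $x$.
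For continuous $\psi \geq 0$, the area formula for the projection along $a$ therefore gives
\[
\int_{\partial^* G^k \cap T_a} \psi(g_k) \, |a \cdot \nu| \, d\cH^n \geq \int_{\cG_a} \psi(H) \, a \cdot \nu \, d\cH^n .
\]
Summing over the vertices and using~\eqref{eqn:vertex}, we obtain
\[
\int_{\partial^* G^k} \psi(g_k) \, \Phi_k(\nu) \, d\cH^n \geq (1+\ve)^{-1} \int_{\cG} \psi(H) \, d\mu .
\]
For $0 \leq \psi \leq 1$, we apply this to $\psi$ and to $1-\psi$. In view of~\eqref{eqn:upper}, it follows that
\[
\Bigl| \int_{\partial^* G^k} \psi(g_k) \, \Phi_k(\nu) \, d\cH^n - \int \psi(H) \, d\mu \Bigr| \leq C \ve \, (1+P_F(E)),
\]
where $C$ is an absolute constant.
Finally, $\{d>\ve\} \subset \Omega_s$ because $\rho \geq d$.
We now take $\ve = (j+1)^{-1}$ and $k \geq j$ large, and define $(F_j,h_j,G_j) := (\Phi_k, g_k - \ve, G^k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HK}]
Since $\Omega$ is bounded and $W \subset W_{F_j}$, there is a $D<\infty$ with $\Gamma_t(G_j) = \varnothing$ for all $t \geq D$ and all $j$.
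By Lemma~\ref{lemma:jacobian} and~\eqref{eqn:law},
\[
|E| = \lim_{j \to \infty} |G_j| \leq \int \int_0^D \Bigl(1 - \frac{tH}{n}\Bigr)_+^n \, dt \, d\mu \leq \frac{n}{n+1} \int \frac{d\mu}{H} . \qedhere
\]
\end{proof}

\section{Rigidity of critical points}\label{section:rigidity}

We first derive the Euler-Lagrange equation.

\begin{lemma}\label{lemma:multiplier}
A set $E$ of finite perimeter with $0<|E|<\infty$ is a critical point of $P_F$ at fixed volume if and only if it satisfies~\eqref{eqn:EL} for some $z \in \partial F(\nu)$ and some constant $H$.
\end{lemma}
\begin{proof}
We have $P_F(f_t(E)) = \int_{\partial^*E} F((\operatorname{cof} Df_t)\nu) \, d\cH^n$.
If $X$ is the initial velocity of $f_t$, the right derivative at $t=0$ is therefore $\mathcal{I}(q_X)$, where
\[
q_X := (\dv X) \nu - DX^T \nu, \qquad \mathcal{I}(q) := \int_{\partial^* E} \max_{z \in \partial F(\nu)} z \cdot q \; d\cH^n .
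\]
The initial velocities of volume preserving families are exactly the fields $X \in C_c^\infty$ with $\int_{\partial^* E} X \cdot \nu = 0$.
Indeed, given such an $X$, we choose $Y$ with $\int_{\partial^*E} Y \cdot \nu \neq 0$ and obtain $f_t = \mathrm{id} + tX + s(t) Y$, with $s'(0)=0$, from the implicit function theorem.

The left-hand side of~\eqref{eqn:EL} is $\int z \cdot q_X \leq \mathcal{I}(q_X)$, so~\eqref{eqn:EL} with constant $H$ implies criticality.
Conversely, suppose that $E$ is critical.
The functional $\mathcal{I}$ is continuous and sublinear on $L^1(\cH^n \mres \partial^* E;\bR^{n+1})$, and it is non-negative on the subspace $\{q_X : \int X \cdot \nu = 0\}$.
By the Hahn-Banach theorem, there is a linear functional that is bounded above by $\mathcal{I}$ and vanishes on this subspace.
It is represented by a bounded Borel map $z$, and the bound by $\mathcal{I}$ means that $z \in \partial F(\nu)$ a.e.
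Thus, $X \mapsto \int z \cdot q_X$ vanishes on the kernel of $X \mapsto \int X \cdot \nu$, so it is a constant multiple of that functional.
\end{proof}

We also need a property of parallel sets that goes back to Kneser~\cite{kneser}.

\begin{lemma}\label{lemma:kneser}
Let $\Phi$ be a norm, let $A$ be a compact set, and let $O_t := A + t \inte W_\Phi$.
Then $t \, P_\Phi(O_t) \leq (n+1) |O_t|$ for every $t>0$.
\end{lemma}
\begin{proof}
If $A = \{a_1,\dots,a_m\}$ is finite, assign each point of $\bR^{n+1}$ to the $\Phi^\circ$-nearest $a_i$ of least index.
By the triangle inequality, the cell of $a_i$ is star-shaped about $a_i$.
Contracting each cell towards its center, we obtain $|O_\sigma| \geq (\sigma/t)^{n+1} |O_t|$ for $\sigma<t$.
The same holds for compact $A$, by exhausting a countable dense subset.
The coarea formula now gives
\[
\int_\sigma^t P_\Phi(O_{t'}) \, dt' \leq |O_t \setminus O_\sigma| \leq \bigl( 1 - (\sigma/t)^{n+1} \bigr) |O_t| .
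\]
We divide by $t-\sigma$, send $\sigma \uparrow t$, and use lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $E$ be a critical point, and write $P := P_F(E)$.
By Lemma~\ref{lemma:multiplier}, the results of Sections~\ref{section:density}--\ref{section:HK} apply with constant $H$.
Since $\Sigma$ is compact, we may take $X(x)=x$ in~\eqref{eqn:stress} to obtain $nP = (n+1) H |E|$.
Thus, $H>0$, and $r := n/H$ satisfies
\begin{equation}\label{eqn:minkowski}
|E| = \frac{rP}{n+1} = P \int_0^r \Bigl(1-\frac tr\Bigr)^n dt .
\end{equation}

\smallskip \noindent \textbf{Step 1: Inner parallel sets.}
Let $G_j$ be given by Proposition~\ref{prop:approximation}, and define $m_j(t) := \mu_j(\Gamma_t(G_j))$.
These functions are non-increasing and vanish for $t \geq D$.
By~\eqref{eqn:law}, we have $m_j \leq P + o(1)$ and $\int |h_j - H| \, d\mu_j \to 0$.
Lemma~\ref{lemma:jacobian} therefore gives
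\begin{equation}\label{eqn:layers}
|\{d_{G_j}>t_0\}| \leq \int_{t_0}^r \Bigl(1 - \frac tr\Bigr)^n m_j(t) \, dt + o(1) \qquad \text{for } 0 \leq t_0 < r .
\end{equation}
For $t_0=0$, the left-hand side tends to $|E|$.
Comparing with~\eqref{eqn:minkowski} and using monotonicity, we see that
\begin{equation}\label{eqn:full-contact}
m_j(t) \to P \qquad \text{for every } t \in (0,r).
\end{equation}
Moreover, $(1+j^{-1})^{-1}(d - j^{-1}) \leq d_{G_j} \leq d$ on $\Omega$, so~\eqref{eqn:layers} also implies
\begin{equation}\label{eqn:inner-volume}
|\{d>r-\sigma\}| \leq (\sigma/r)^{n+1} |E| \qquad \text{for every } \sigma \in (0,r).
\end{equation}

\smallskip \noindent \textbf{Step 2: Inscribed Wulff shapes.}
Fix $t \in (0,r)$, and consider the set $O_j := \{d_{G_j} \geq t\} + t \inte W_{F_j} \subset G_j$.
At each $x \in \Gamma_t(G_j)$, it contains a smooth Wulff shape with $x$ on its boundary, so it blows up to the same half-space as $G_j$.
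Hence, $m_j(t) \leq P_{F_j}(O_j)$.
For large $j$, we also have $O_j \subset \{d \geq t\} + rW$.
By Lemma~\ref{lemma:kneser} and~\eqref{eqn:full-contact},
\[
\frac{tP}{n+1} \leq \bigl| \{d \geq t\} + rW \bigr| .
\]
As $t \uparrow r$, the compact sets on the right decrease to $A + rW$, where $A := \{d \geq r\}$.
Thus, $|A + rW| \geq |E|$ by~\eqref{eqn:minkowski}.
Since $A + rW \subset \Omega \cup \Sigma$, we conclude that $E = A+rW$ up to a null set.

\smallskip \noindent \textbf{Step 3: The centers.}
If $A$ contains $m$ distinct points, then $\{d>r-\sigma\}$ contains $m$ disjoint translates of $\sigma \inte W$ for small $\sigma$.
By~\eqref{eqn:inner-volume}, this requires $m |rW| \leq |E|$.
Therefore, $A = \{c_1,\dots,c_m\}$ is finite, and
\[
m |rW| \leq |E| = |A+rW| \leq m |rW| .
\]
It follows that the sets $c_i + rW$ have disjoint interiors.
Since $r P_F(rW) = (n+1)|rW|$, the identity~\eqref{eqn:minkowski} also gives $P_F(E) = m P_F(rW)$.
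At $\cH^n$-a.e.\ point common to two of these sets, $E$ has density one.
An intersection of positive $\cH^n$-measure would therefore force $P_F(E) < m P_F(rW)$.
This proves that $E$ has the stated form.

\smallskip
Conversely, let $E$ have this form, and let $z(x) := (x-c_i)/r$ on $c_i+rW$.
On the boundary of this set, $z \in \partial F(\nu)$ and the integrand on the left of~\eqref{eqn:EL} equals $\nu \cdot (z \dv X - DX\,z)$.
For smooth $X$, we have $\dv (z \dv X - DX \, z) = \frac nr \dv X$.
Applying the divergence theorem and summing over $i$, we obtain~\eqref{eqn:EL} with $H = n/r$.
By Lemma~\ref{lemma:multiplier}, $E$ is critical.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
The set $E$ is critical, so Theorem~\ref{thm:main} gives $E = \bigcup_{i=1}^m (c_i + rW)$ with $P_F(E) = mP_F(rW)$ and $F^\circ(c_i-c_j) \geq 2r$ for $i \neq j$.
Suppose that $m \geq 2$.
We replace each $c_i$ by $(1+\eta)c_i$, and two of the radii by $r(1 \pm \tau)^{1/(n+1)}$, where $0<\tau \ll \eta \ll 1$.
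The new Wulff shapes are disjoint, and their union has volume $|E|$ and is arbitrarily close to $E$ in measure.
Its $F$-perimeter is smaller than $P_F(E)$, because $t \mapsto t^{n/(n+1)}$ is strictly concave.
This contradiction shows that $m=1$.
\end{proof}

\end{document}
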